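\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Exponential mixing is not robust]{Exponential mixing of Axiom A flows is not robust}
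\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq3$ we construct a $\cC^\infty$ Axiom~A flow with a basic set that mixes exponentially for all Gibbs measures and is a $\cC^\infty$ limit of non-mixing ones. This answers a question of Ara\'ujo, Butterley and Varandas. For attractors we show that the rate is not robust: in every dimension $d\geq4$ there is an attractor with $\cC^\infty$ stable foliation and exponentially mixing SRB measure which is a $\cC^\infty$ limit of attractors whose rates of mixing tend to zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $X^t$ be an Axiom~A flow~\cite{Sm} on a closed manifold $M$, and let $\Lambda$ be a basic set which is neither an equilibrium nor a closed orbit. Every H\"older potential has a unique equilibrium state on $\Lambda$, called its Gibbs measure. When $\Lambda$ is an attractor, one of these is the SRB measure~\cite{BR}. Having fixed such a measure $\mu$, write
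\[
\rho_{\phi,\psi}(t)=\int\phi\circ X^t\cdot\psi\,d\mu-\int\phi\,d\mu\int\psi\,d\mu .
\]
For $k\geq1$, the \emph{rate of mixing} $\gamma_k(X)$ is the supremum of those $\gamma\geq0$ for which there is $C$ with
$|\rho_{\phi,\psi}(t)|\leq C\|\phi\|_{\cC^k}\|\psi\|_{\cC^k}e^{-\gamma t}$ for all $\phi,\psi\in\cC^k(M)$ and $t\geq0$. The flow \emph{mixes exponentially} if $\gamma_k(X)>0$. By approximation this property does not depend on $k$, and it is equivalent to exponential decay for H\"older observables.

Ruelle~\cite{Ru} and Pollicott~\cite{Po} used locally constant return times to produce basic sets which mix slowly. After the work of Chernov~\cite{Ch}, exponential mixing was obtained by Dolgopyat~\cite{Do1} for Anosov flows whose strong foliations are $\cC^1$ and not jointly integrable, and by Liverani~\cite{Li} for contact Anosov flows. Neither hypothesis is open. Dolgopyat~\cite{Do2} proved that exponential mixing holds for an open and dense set of H\"older roofs over a subshift of finite type. Field, Melbourne and T\"or\"ok~\cite{FMT} proved that superpolynomial mixing holds for an open and dense set of smooth Axiom~A flows.

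The first open sets of exponentially mixing Axiom~A flows are due to Ara\'ujo, Butterley and Varandas~\cite{ABV}, who combined a smooth stable foliation with the estimates of~\cite{BV,AGY}. Open sets of Anosov flows were found by Butterley and War~\cite{BW} and by Tsujii~\cite{Ts}. Tsujii's theorem concerns generic volume-preserving flows in dimension three, and it gives a rate which is locally uniform in the flow. Tsujii and Zhang proved that every topologically mixing $\cC^\infty$ Anosov flow in dimension three mixes exponentially~\cite{TZ1}. They have recently extended the locally uniform rate, in the generic volume-preserving case, to diffeomorphisms near the time-one map~\cite{TZ2}.

These results suggest that exponential mixing, once present, survives small smooth perturbations, and with a comparable rate. Whether it always survives was asked in~\cite[\S\S1--2]{ABV}. In this article we show that both expectations fail, even in the $\cC^\infty$ topology and even when the perturbation only changes the speed along the orbits.

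\section{Results \& Outline of the Proof}

Vector fields are given the $\cC^\infty$ topology. A \emph{time change} of $X$ is the product of $X$ with a positive smooth function. It has the same basic sets as $X$.

\begin{maintheorem}\label{thm:A}
For every $d\geq3$ there are a $\cC^\infty$ Axiom~A vector field $X$ on a closed $d$-manifold, a basic set $\Lambda$, and time changes $X_n\to X$ such that:
\begin{enumerate}
\item $X$ mixes exponentially for every Gibbs measure on $\Lambda$;
\item no invariant measure of $X_n$ on $\Lambda$ is mixing.
\end{enumerate}
\end{maintheorem}

Thus the question of~\cite{ABV} has a negative answer in every $\cC^r$ topology, $1\leq r\leq\infty$. The basic set in Theorem~\ref{thm:A} is a horseshoe. Our second result concerns attractors and SRB measures.

\begin{maintheorem}\label{thm:B}
For every $d\geq4$ there are a $\cC^\infty$ Axiom~A vector field $X$ on a closed $d$-manifold, an attractor $\Lambda$, and time changes $X_n\to X$ such that, for the respective SRB measures on $\Lambda$:
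\begin{enumerate}
\item $X$ has a $\cC^\infty$ stable foliation near $\Lambda$ and mixes exponentially;
\item $\gamma_k(X_n)\to0$ as $n\to\infty$, for every $k\geq1$.
\end{enumerate}
\end{maintheorem}

So the rate of mixing is not lower semicontinuous, and it need not be bounded away from zero near an exponentially mixing attractor. Note that the constant $C$ in the definition of $\gamma_k(X_n)$ is allowed to depend on $n$. Item~(1) will follow from the next result, which we quote in the form given in the erratum to~\cite{ABV}.

\begin{theorem}[\cite{ABV}]\label{thm:ABV}
Consider an attractor of a $\cC^2$ Axiom~A flow with one-dimensional unstable bundle and $\cC^2$ stable foliation. Its SRB measure mixes exponentially unless the stable and unstable foliations are jointly integrable.
\end{theorem}

Theorem~\ref{thm:A} is proved in Section~\ref{sec:horseshoe}. We write down a return time which is approximated superexponentially well by locally constant functions, but which has a term of every dyadic size. The second property is enough to run Dolgopyat's method of majorants~\cite{Do1,Do2}.

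The attractor of Theorem~\ref{thm:B} is constructed in Section~\ref{sec:attractor}. It projects onto a toral automorphism with expansion $\lambda$, and its temporal distance is the area on the torus, as for the prequantum cat map~\cite{Fa}. The Birkhoff sums of the return time are then sums of interactions between pairs of symbols. Since $\lambda$ is a Pisot number, at a frequency $b\in2\pi\lambda^n\bZ$ the interactions are almost trivial modulo $2\pi$, except for pairs at distance close to $n$. This use of Pisot numbers goes back to Erd\H{o}s~\cite{Er}.

In Section~\ref{sec:resonance} we remove the remaining interactions. A time change of size $1/N$, supported near one point, multiplies each interaction by $1-q/N$, where $q$ counts the visits to that point between the two symbols. A slow drift of the non-integrability with the scale is familiar from~\cite{HK} and~\cite[\S2]{Ts}. We make it produce an exact cancellation, on a horseshoe of almost full entropy where the visits are periodic. A second, complex, time change damps all other orbits, and the maximum principle replaces it by a real one. This last step is in the spirit of Herman's subharmonicity argument~\cite{He}; see~\cite{BN} for complex deformations applied to resonances. Section~\ref{sec:rate} deduces the bound on the rate.

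We do not settle the corresponding questions for Anosov flows, and we do not claim that the flows $X_n$ of Theorem~\ref{thm:B} fail to mix exponentially. Both theorems are compatible with Dolgopyat's conjecture~\cite{Do2} that exponential mixing holds on an open and dense set.

\subsection*{Notation}
All our flows are suspensions of a $\cC^\infty$ Axiom~A diffeomorphism $F$ of a closed manifold $Z$. Fix a smooth $\omega_0\geq0$ supported in $(0,1)$ with integral one. For a smooth $\tau\colon Z\to[1,\infty)$, the vector field
\[
X_\tau=\bigl(1+(\tau(z)-1)\,\omega_0(t)\bigr)^{-1}\partial_t
\]
on the mapping torus $M$ of $F$ generates the suspension flow with return time $\tau$. These fields are Axiom~A, are time changes of one another, and depend continuously on $\tau$.

On a subshift of finite type, given $\vartheta\in(0,1)$, two sequences are at distance $\vartheta^l$ if $l$ is the least modulus of an index at which they differ. We write $\cB$ for the complex Lipschitz functions on the one-sided shift, with norm $\|h\|=\|h\|_\infty+\Lip h$. The largest oscillation of $h$ on a cylinder of length $l$ is $\var_lh$, and $S_nh=\sum_{t<n}h\circ\sigma^t$.

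\section{Horseshoes with flat return time}\label{sec:horseshoe}

In this section we prove Theorem~\ref{thm:A}. Let $F$ have a basic set $\Omega$ conjugate to the full shift on $\{-1,1\}^{\bZ}$. For example, take Smale's horseshoe diffeomorphism of $S^2$, multiplied by a north--south map of $S^{d-3}$ when $d>3$. The coordinate $x_0$ is locally constant on $\Omega$, so it extends to a smooth function $Z\to[-1,1]$. Put $x_j=x_0\circ F^j$ and
\begin{equation}\label{eq:flat}
\tau=2+\sum_{n\geq2}x_0x_nY_n,\qquad Y_n=\epsilon_n\sum_{j=1}^{n-1}2^{-j}x_j,\qquad\epsilon_n=2^{-(n-1)(n-2)/2}.
\end{equation}
We have $\epsilon_{n+1}=2^{1-n}\epsilon_n$ and $|Y_n|\leq\epsilon_n-\epsilon_{n+1}$. Hence $1\leq\tau\leq3$, and $\var_l\tau\leq2\epsilon_l$ on the one-sided shift for $l\geq2$.

The $n$-th term of the series has $\cC^k$ norm at most $\epsilon_nC_k^n$, so the partial sums $\tau_n$ converge to $\tau$ in $\cC^\infty$. On $\Omega$ the function $\tau_n$ takes values in $\epsilon_{n+1}\bZ$. Therefore $(z,t)\mapsto\exp(2\pi it/\epsilon_{n+1})$ is a continuous eigenfunction of the suspension of $\Omega$ under $\tau_n$. This proves item~(2) of the theorem, with $X=X_\tau$ and $X_n=X_{\tau_n}$.

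Every Gibbs measure of $X$ on $\Lambda$ is the suspension of a Gibbs measure $\mu$ of the shift~\cite{BR}. Let $\cL h(x)=\sum_{\sigma y=x}g(y)h(y)$ be its normalised transfer operator, so that $\cL1=1$ and $\cL^*\mu=\mu$. Take any $\vartheta$ close enough to $1$ that $\log g\in\cB$. For $s=a+ib$ let $\cL_sh=\cL(e^{-s\tau}h)$. We shall find $a_0,b_0,C>0$ and $\rho<1$ such that
\begin{equation}\label{eq:dolgo}
\|\cL_s^N\|\leq C|b|^2\rho^N\qquad\text{for } |a|\leq a_0,\ |b|\geq b_0,\ N\geq0 .
\end{equation}
This bound implies that $e^{ib\tau}$ is not a coboundary for any $b\neq0$, since otherwise the same would hold for all multiples of $b$. So the flow is weakly mixing. It is a standard consequence of Pollicott's formula for the Laplace transform of $\rho_{\phi,\psi}$ that a weakly mixing suspension satisfying~\eqref{eq:dolgo}, for all $\vartheta$ near $1$, mixes exponentially~\cite{Po,Do1,Do2}. It therefore suffices to prove~\eqref{eq:dolgo}.

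Put $\eta=(1-\vartheta)/100$. From now on $|a|\leq1/10$ and $|b|$ is large.

\begin{lemma}\label{lem:scale}
There are integers $n$ and $j$, with $1\leq j\leq n-2$ and $n\to\infty$ as $|b|\to\infty$, such that $\beta:=|b|\epsilon_n2^{-j}$ satisfies
\[
\eta/40\leq\beta\leq1/10,\qquad|b|\epsilon_{n+1}\leq\eta\beta .
\]
\end{lemma}

\begin{proof}
Let $n$ be the largest integer with $|b|\epsilon_n\geq\eta/20$, and let $j\geq1$ be the least integer with $\beta\leq1/10$. If $j>1$, then $\beta>1/20$ and $|b|\epsilon_{n+1}<\eta/20<\eta\beta$. If $j=1$, then $\beta\geq\eta/40$ and $|b|\epsilon_{n+1}=2^{2-n}\beta\leq\eta\beta$. In both cases $2^{j+1-n}\leq\eta$, so $j\leq n-2$.
\end{proof}

Since $n$ is large, it follows that
\begin{equation}\label{eq:var}
\var_{l+1}\log g+|s|\var_{l+1}\tau\leq3\eta\beta\vartheta^{l-n}\qquad\text{for all }l\geq n .
\end{equation}
Put $\delta=\beta/10$. Call a pair $(h,H)$ \emph{admissible} if $H>0$, $|h|\leq H$, and
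\[
|h(x)-h(x')|\leq\delta\vartheta^{l-n}H(x),\qquad H(x')\leq\exp(\delta\vartheta^{l-n})H(x)
\]
whenever $x$ and $x'$ lie in the same cylinder of length $l\geq n$. For a word $v=v_1\dots v_{n-1}$ let $Y(v)=\epsilon_n\sum_i2^{-i}v_i$. Call $v$ \emph{good} if $\dist(4bY(v),2\pi\bZ)\geq4\beta$. Finally let $c=\frac18(1-\cos(\eta/40))$.

\begin{lemma}\label{lem:cancel}
For every admissible pair $(h,H)$ there is a function $\chi$ of the first $n+1$ symbols, with values in $\{1-c,1\}$, such that:
\begin{enumerate}
\item for each good $v$, we have $\chi=1-c$ on one of the four cylinders $[\pm1,v,\pm1]$;
\item the pair $\bigl(\cL_sh,\ e^{3|a|}\cL(\chi H)\bigr)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The two regularity conditions hold for any choice of $\chi$. Indeed, let $x,x'$ lie in a cylinder of length $l\geq n$. Corresponding preimages lie in a cylinder of length $l+1$, on which $\chi$ is constant. By~\eqref{eq:var},
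\[
|\cL_sh(x)-\cL_sh(x')|\leq(\delta\vartheta+5\eta\beta)\,\vartheta^{l-n}e^{3|a|}\cL H(x),
\]
and $\delta\vartheta+5\eta\beta=\delta(1+\vartheta)/2\leq(1-c)\delta$. Likewise $\log\cL(\chi H)$ varies by at most $(\delta\vartheta+3\eta\beta)\vartheta^{l-n}\leq\delta\vartheta^{l-n}$.

It remains to choose $\chi$ so that $|\cL_sh|\leq e^{3|a|}\cL(\chi H)$. We select one cylinder for each good $v$, and set $\chi=1$ elsewhere. For $x\in[v]$ let $y^\pm=(\pm1,x)$ and $z_\pm=(ge^{-s\tau}h)(y^\pm)$, so that $\cL_sh(x)=z_++z_-$.

Suppose that $|h|\leq H/2$ at some point of $[\iota,v]$, where $\iota=\pm1$. Then $|h|\leq3H/4$ on all of $[\iota,v]$, and we select $[\iota,v,1]$.

Otherwise $\arg h$ varies by at most $3\delta$ on each of $[1,v]$ and $[-1,v]$. By~\eqref{eq:flat}, the difference $\tau(y^+)-\tau(y^-)$ is the sum of a function of $v$, the term $2x_{n-1}Y(v)$, and a remainder of modulus at most $2\epsilon_{n+1}$. So the values of $\arg(z_+/z_-)$ at a point of $[v,1]$ and at a point of $[v,-1]$ differ by $-4bY(v)$, up to an error of at most $6\delta+4\eta\beta<\beta$. As $v$ is good, there is $\iota'=\pm1$ such that the angle between $z_+$ and $z_-$ is at least $\beta$ throughout $[v,\iota']$. There
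\[
|z_++z_-|\leq|z_+|+|z_-|-\tfrac12(1-\cos\beta)\min|z_\pm| .
\]
Choose the sign $\iota$ for which $(gH)(y^\iota)$ is the smaller of the two values at one point of $[v,\iota']$. Since $\log(gH)$ varies by at most $2\delta$ on cylinders of length $n+1$, we get $\min|z_\pm|\geq\frac14e^{3|a|}(gH)(y^\iota)$ on $[v,\iota']$. We select $[\iota,v,\iota']$.
\end{proof}

\begin{lemma}\label{lem:L2}
There is $\rho_0<1$, independent of $s$, such that $\|\cL_s^Nh\|_{L^2(\mu)}\leq e^{3|a|N}\rho_0^N\|h\|$ for all $h\in\cB$ and $N\geq0$.
\end{lemma}

\begin{proof}
For $h\neq0$ the pair $(h,\|h\|)$ is admissible, because $\vartheta^n\leq\delta$. Iterating Lemma~\ref{lem:cancel} gives functions $\chi_t$ and majorants $H_t\geq|\cL_s^th|$. By the Cauchy--Schwarz inequality,
\[
H_{t+1}^2\leq e^{6|a|}\cL(\chi_t^2)\,\cL(H_t^2)\leq e^{6|a|}(1-c'\one_{E_t})\,\cL(H_t^2).
\]
Here $c'=c\min g$, and $E_t$ is a union of cylinders of length $n$ which contains one of $[v,\pm1]$ for each good $v$. Let $G$ be the union of the good cylinders $[v]$, and put
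\[
U=\sum_{t<N}\one_{E_t}\circ\sigma^t,\qquad V=\sum_{t<N}\one_G\circ\sigma^t .
\]
Then $\int H_N^2\,d\mu\leq e^{6|a|N}\|h\|^2\int(1-c')^U\,d\mu$.

By the Gibbs property, given all earlier symbols, each value of the next symbol has probability at least some $p_0>0$. Conditioning successively on the symbols before $x_{t+n-1}$ gives
\[
\int(1-c')^U(1-c'p_0)^{-V}\,d\mu\leq1 .
\]

Now fix $v_1,\dots,v_{j-1}$. The two choices $v_j=v_{j+1}=\pm1$ place $4bY(v)$ in the two intervals $\theta_0\pm[4\beta,8\beta]$, whatever the later symbols are, where $\theta_0$ depends only on the fixed symbols. One of these intervals is at distance at least $4\beta$ from $2\pi\bZ$. So one of the two choices forces $v$ to be good. Using this at the even times $t$ gives $\int(1-c'p_0)^V\,d\mu\leq(1-c'p_0^3)^{N/2}$. By the Cauchy--Schwarz inequality again,
\[
\int(1-c')^U\,d\mu\leq\int(1-c')^{U/2}\,d\mu\leq(1-c'p_0^3)^{N/4}.\qedhere
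\]
\end{proof}

To finish, recall the standard bounds~\cite{PP}, in which $\rho_1<1$:
\begin{gather*}
\|\cL_s^Nh\|\leq Ce^{3|a|N}\bigl(|b|\,\|h\|_\infty+\vartheta^N\Lip h\bigr),\\
\|\cL_s^Nh\|_\infty\leq e^{3|a|N}\bigl\|\cL^N|h|\bigr\|_\infty\leq e^{3|a|N}\bigl(\|h\|_{L^1(\mu)}+C\rho_1^N\|h\|\bigr).
\end{gather*}
Together with Lemma~\ref{lem:L2} they give $\|\cL_s^{3N}\|\leq C|b|^2e^{9|a|N}\max(\rho_0,\rho_1,\vartheta)^N$, and the same bound for the powers $3N+1$ and $3N+2$. For small $a_0$ this is~\eqref{eq:dolgo}, and Theorem~\ref{thm:A} is proved.

\section{An attractor with $\cC^\infty$ stable foliation}\label{sec:attractor}

Here we construct the flow $X$ of Theorem~\ref{thm:B}. We take $d=4$. For $d>4$, multiply the diffeomorphism below by a north--south map of $S^{d-4}$ and pull back all the other objects.

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda>1>\lambda^{-1}$ and orthonormal eigenvectors $e_u,e_s$. Let $u,v$ be the corresponding linear coordinates on $\bR^2$. We use Smale's DA diffeomorphism of $\bT^2$ \cite{Sm}, \cite[\S8.8]{Ro}. It has the form $z\mapsto Az+\varrho(z)e_s$ with $\varrho$ smooth. Its nonwandering set consists of a source at $0$ and a mixing hyperbolic attractor with stable direction $e_s$. On $Z=\bT^2\times(\bR\cup\{\infty\})$ define
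\[
F(z,w)=\bigl(Az+\varrho(z)e_s,\ \lambda^{-1}w-\varrho(z)\bigr).
\]
This is a smooth diffeomorphism. Along the fibres it has an attracting invariant graph and the repelling graph $w=\infty$. Its nonwandering set consists of the parts of these two graphs over the nonwandering set of the DA map. On it the derivative is block triangular with hyperbolic diagonal blocks, so $F$ is Axiom~A.

Let $\Omega$ be the part of the attracting graph over the DA attractor. It is a mixing attractor with $E^s=\ker du$ and $\dim E^u=1$. The smooth map
\[
\pi\colon\bT^2\times\bR\to\bT^2,\qquad\pi(z,w)=z+we_s,
\]
satisfies $\pi\circ F=A\circ\pi$. Hence it sends each unstable manifold of $\Omega$ onto an unstable line of $A$.

The invariant open set $O=(\bT^2\setminus\{0\})\times\bR$ has $H^2(O;\bR)=0$, so $\pi^*(dv\wedge du)=d\alpha$ for a smooth $1$-form $\alpha$ on $O$. The form $F^*\alpha-\alpha$ is closed. On $H^1(O;\bR)\cong H^1(\bT^2;\bR)$ the map $F^*-1=A^*-1$ is invertible. After adding a closed form to $\alpha$ we may therefore assume that
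\begin{equation}\label{eq:roof}
F^*\alpha-\alpha=d\tau .
\end{equation}
We keep $\tau$ on a compact trapping neighbourhood of $\Omega$, extend it smoothly to $Z$, and add a large constant, specified below. Let $X=X_\tau$, and let $\Lambda$ be the suspension of $\Omega$.

\begin{lemma}\label{lem:mix}
The stable foliation of $X$ near $\Lambda$ is $\cC^\infty$, and the SRB measure mixes exponentially.
\end{lemma}

\begin{proof}
View the suspension as the quotient of $Z\times\bR$ by $(y,t)\mapsto(Fy,t-\tau(y))$. By~\eqref{eq:roof}, the form $dt+\alpha$ descends to a flow-invariant form near $\Lambda$. It must vanish on strong stable and strong unstable manifolds. The stable bundle is thus $\ker(dt+\alpha)\cap\ker du$, which is smooth.

By Stokes' theorem, the time displacement around a small stable--unstable quadrilateral is, up to sign, the area of the rectangle onto which $\pi$ projects it. If the foliations were jointly integrable, $\pi$ would be constant on the intersection of $\Omega$ with each small stable disk. By the local product structure, $\pi(\Omega)$ would then lie in finitely many bounded segments. But $\pi(\Omega)$ contains a whole unstable line. So Theorem~\ref{thm:ABV} applies.
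\end{proof}

We now pass to symbolic dynamics~\cite{Bo,PP}. Fix a Markov partition $\{R_i\}$ of $\Omega$ of small diameter, with boundary $\partial R$ and coding map $p\colon\Sigma\to\Omega$. Since $F^*du=\lambda\,du$, the SRB measure of $F$ is the image of the measure of maximal entropy $\mu$ of $\Sigma$, whose entropy is $\log\lambda$. On the one-sided shift $\Sigma^+$ we use from now on the operator
\[
\cL h(x)=\lambda^{-1}\sum_{\sigma y=x}h(y).
\]
It satisfies $\sup_n\|\cL^n1\|_\infty<\infty$. Moreover $\mu=h_0\nu$ on $\Sigma^+$, where $\cL^*\nu=\nu$ and $h_0>0$ is locally constant.

Fix $\vartheta>\lambda^{-1/2}$ close to $1$. By Sinai's lemma, each $f\in\cC^1(Z)$ can be written as
\[
f\circ p=f^++\kappa\circ\sigma-\kappa,\qquad f^+\in\cB,\qquad\|\kappa\|_\infty+\Lip\kappa\leq C\|df\|_\infty .
\]
We choose the additive constant in $\tau$ so large that $f\geq2$ and $2\leq f^+\leq R_0$ whenever $\|f-\tau\|_{\cC^1}\leq1$, for some constant $R_0$. We also fix $a_0\in(0,1/2)$ with
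\begin{equation}\label{eq:a0}
\vartheta e^{2a_0R_0}<1 .
\end{equation}

On a ball around each $R_i$ choose a lift $\pi_i$ of $\pi$ to $\bR^2$, and write $\alpha=\pi_i^*(v\,du)+df_i$. We take the rectangles much smaller than these balls. For each allowed transition $i\to j$ there is then $\delta_{ij}\in\bZ^2$ with $\pi_j\circ F=A\pi_i-\delta_{ij}$ on a connected neighbourhood of $R_i$. There~\eqref{eq:roof} integrates to
\[
\tau=c_{ij}-v(\delta_{ij})\,u\circ\pi_j\circ F+f_j\circ F-f_i
\]
for a constant $c_{ij}$. For $x\in\Sigma$ write $\delta_n=\delta_{x_nx_{n+1}}$ and $c_n=c_{x_nx_{n+1}}$, and let $(u_n,v_n)$ be the coordinates of $\pi_{x_n}(p\sigma^nx)$. These sequences are bounded, so
\[
u_n=\sum_{j\geq n}\lambda^{n-j-1}u(\delta_j),\qquad v_n=-\sum_{i<n}\lambda^{i-n+1}v(\delta_i).
\]
Define the \emph{interactions} $I_{ij}=\lambda^{i-j}v(\delta_i)u(\delta_j)$ for $i<j$. With the Lipschitz function $\kappa_0(x)=f_{x_0}(px)$ we obtain
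\begin{equation}\label{eq:inter}
\tau\circ p=c_0-\sum_{j>0}I_{0j}+\kappa_0\circ\sigma-\kappa_0,\qquad u_0v_0=-\sum_{i<0\leq j}I_{ij}.
\end{equation}
For $\delta,\delta'$ in the finite set of the $\delta_{ij}$ and for $n\in\bZ$ we have
\begin{equation}\label{eq:pisot}
\dist\bigl(\lambda^nv(\delta)u(\delta'),\bZ\bigr)\leq C\lambda^{-|n|}.
\end{equation}
This is clear for $n\leq0$. For $n>0$ it holds because $\lambda^nv(\delta)u(\delta')-\lambda^{-n}u(\delta)v(\delta')=\pm\det(\delta,A^n\delta')$ is an integer.

\section{Time changes with a slow resonance}\label{sec:resonance}

This section contains the main step in the proof of Theorem~\ref{thm:B}.

\begin{proposition}\label{prop:res}
Let $k\geq1$ and $0<\epsilon<a_0/10$. There are $\tau'\in\cC^\infty(Z)$ with $\|\tau'-\tau\|_{\cC^k}<\epsilon$, a function $r'\geq1$ in $\cB$, and a complex number $s\neq0$ with $\Re s\geq-10\epsilon$, such that:
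\begin{enumerate}
\item $\tau'\circ p-r'$ is the coboundary of a Lipschitz function on $\Sigma$;
\item $\cL(e^{-sr'}h)=h$ for some non-zero $h\in\cB$.
\end{enumerate}
\end{proposition}

\subsection*{The first time change}
Choose a word $\omega$ whose cylinder is mapped by $p$ into the complement of $\partial R$. The stable boundary of the partition is forward invariant and the unstable boundary is backward invariant. So $p(x)\notin\partial R$ if $\omega$ occurs in $x$ infinitely often in both directions.

Let $\Sigma'\subset\Sigma$ consist of the sequences in which every window of length $L_0$ contains $\omega$. For large $L_0$ this is a mixing subshift of finite type, since its sequences can be glued at occurrences of $\omega$. Inserting $\omega$ periodically in arbitrary sequences shows that its entropy exceeds $\log\lambda-\epsilon$ when $L_0$ is large. Fix such an $L_0$. Since $\Omega$ contains whole unstable curves, $\partial R$ is not empty, and so $\Sigma'\neq\Sigma$.

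Choose $x^*\in\Sigma\setminus\Sigma'$ whose two tails agree with tails of sequences in $\Sigma'$. Let $K$ be the union of $\Sigma'$ and the orbit of $x^*$. Then $K$ is compact, $x^*$ is isolated in $K$, and $p(K)\cap\partial R=\emptyset$. In particular $p$ is injective on $K$. We can therefore choose smooth functions $\chi_i,\chi_*\colon Z\to[0,1]$ as follows.
\begin{itemize}
\item $\chi_i=1$ near $p(K)\cap R_i$, and $\chi_i=0$ on all other rectangles.
\item $\chi_*=1$ near $p(x^*)$, $\chi_*=0$ near $p(K\setminus\{x^*\})$, and $\chi_*$ is supported in the domain of $\pi_{x_0^*}$.
\end{itemize}
There is $C_*>1$ such that, for every $L\geq1$ and every set $S$ of words of length $L$,
\begin{equation}\label{eq:Ck}
\Bigl\|1-\sum_{w\in S}\prod_{t<L}\chi_{w_t}\circ F^t\Bigr\|_{\cC^k}\leq C_*^L .
\end{equation}
Fix an integer $N$ so large that $\lambda^N>C_*^3$ and that
\[
\tau_1=\tau-\tfrac1N\,\chi_*\cdot(uv)\circ\pi_{x_0^*}
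\]
satisfies $\|\tau_1-\tau\|_{\cC^k}<\epsilon/2$. Let $r=\tau_1^+$.

The last parameter is a large integer $m$. In the rest of this section $o(1)$ refers to $m\to\infty$, and constants $C$ may depend on all earlier choices but not on $m$. Put
\[
\ell=\lfloor\sqrt m\rfloor,\qquad b=2\pi N\lambda^{Nm}.
\]

\subsection*{A horseshoe with almost constant phase}
A \emph{block} is an allowed word $w_0\dots w_{m-1}$ which begins with $x^*_0\dots x^*_\ell$, ends with $x^*_{-\ell}\dots x^*_{-1}$, and whose part with indices in $[\ell/4,m-\ell/4]$ is a word of $\Sigma'$. Blocks can be concatenated freely. As $\Sigma'$ is mixing, there are at least $C^{-1}(\lambda e^{-\epsilon})^{m-2\ell}$ of them. For a set $\cW$ of blocks, $\cW^{\bZ}\subset\Sigma$ denotes the set of concatenations with a block starting at $0$, and $H_0$ denotes its projection to $\Sigma^+$.

Let $x$ be such a concatenation. For each $t$, the sequence $\sigma^tx$ agrees on $[-\ell/4,\ell/4]$ with a point of $K$. This point can be taken to be $x^*$ if $t\in m\bZ$, and in $K\setminus\{x^*\}$ otherwise. For large $m$ it follows that
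\begin{equation}\label{eq:cutoff}
\chi_{x_t}(p\sigma^tx)=1,\qquad\chi_*(p\sigma^tx)=\one_{m\bZ}(t).
\end{equation}
It also follows that the \emph{marker} $x^*_{-\ell}\dots x^*_\ell$ occurs in $x$ centred at the multiples of $m$ and nowhere else.

\begin{lemma}\label{lem:phase}
There are a set $\cW$ of blocks with $\bigl|\log(\lambda^{-m}\#\cW)\bigr|\leq2\epsilon m$, numbers $T\geq m$ and $\theta\in[0,2\pi)$, and a function $\kappa$ on $H_0$ with $\|\kappa\|\leq C$, such that $\hat r=S_mr+\kappa-\kappa\circ\sigma^m$ satisfies, uniformly on $H_0$,
\[
\hat r=T+o(1),\qquad e^{ib\hat r}=e^{i\theta}+o(1).
\]
\end{lemma}

\begin{proof}
We first allow all blocks. Let $J_{q,q'}$ be the sum of the $I_{ij}$ with $i<j$, $\lfloor i/m\rfloor=q$ and $\lfloor j/m\rfloor=q'$. By~\eqref{eq:inter} and~\eqref{eq:cutoff}, on two-sided concatenations $S_mr$ is cohomologous under $\sigma^m$ to
\[
\sum_{0\leq i<m}c_i-\sum_{q\geq0}J_{0,q}+\frac1N\sum_{q<0\leq q'}J_{q,q'} .
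\]
Now $J_{q,q'}=J_{0,q'-q}\circ\sigma^{qm}$, and each positive difference $q'-q$ occurs $q'-q$ times in the last sum. So $S_mr$ is cohomologous to
\begin{equation}\label{eq:rhat}
\hat r=T(w)+\sum_{q\geq1}\frac{q-N}{N}J_{0,q},\qquad T(w):=\sum_{0\leq i<m}c_i-J_{0,0},
\end{equation}
where $w$ is the block starting at $0$. The transfer function in this last step is a sum of the $I_{ij}$ with $i<0\leq j$, with coefficients of modulus at most $j-i$. Hence the total transfer function $\kappa$ has Lipschitz norm at most $C$. It depends only on the future. Indeed $S_mr$ and $\hat r$ do, so for $x,x'$ with the same future we have $\kappa(x)-\kappa(x')=\kappa(\sigma^{qm}x)-\kappa(\sigma^{qm}x')\to0$.

Call an index \emph{free} if its residue modulo $m$ lies in $[\ell,m-\ell)$. If neither $i$ nor $j$ is free, $I_{ij}$ is the same for all concatenations, and contributes only a constant to~\eqref{eq:rhat}. If $I_{ij}$ occurs in $J_{0,q}$ with $q\geq1$ and one of $i,j$ is free, then
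\[
|j-i-qm|\leq m-\ell .
\]
Such terms contribute $O(m^2\lambda^{-\ell})=o(1)$ to $\hat r$ in total. Each contributes to $b\hat r$ the amount
\[
2\pi(q-N)\,\lambda^{Nm-(j-i)}\,v(\delta_i)u(\delta_j).
\]
This is zero for $q=N$. For $q\neq N$ we have $|Nm-(j-i)|\geq(|q-N|-1)m+\ell$. By~\eqref{eq:pisot}, the total contribution to $b\hat r$ is within
\[
C\sum_{q\neq N}|q-N|\,m^2\lambda^{-(|q-N|-1)m-\ell}=o(1)
\]
of $2\pi\bZ$.

Finally, $|T(w)|\leq Cm$. By the pigeonhole principle there is a set $\cW$, containing a proportion at least $C^{-1}m^{-3}$ of the blocks, on which both $T(w)$ and $e^{ibT(w)}$ vary by at most $1/m$. Since also $\#\cW\leq C\lambda^m$, it has the required size. Evaluating $\hat r$ at a fixed point of $\sigma^m$ and using $r\geq2$ gives $T\geq m$.
\end{proof}

\subsection*{Damping the other orbits}
Let $H_i=\sigma^iH_0$ and $H=\bigcup_{i<m}H_i\subset\Sigma^+$. An \emph{$H$-word} is a word occurring in $H$. The markers determine where the blocks begin. Therefore the sets $H_i$ are at mutual distance at least $\vartheta^{3m}$, and a word of length at least $3m$ is an $H$-word as soon as all its subwords of length $3m$ are. Let $B$ be the set of $x$ for which $x_0\dots x_{3m-1}$ is not an $H$-word. Define
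\[
\varphi=1-\sum_w\prod_{t<3m}\chi_{w_t}\circ F^t\in\cC^\infty(Z),
\]
summing over the $H$-words of length $3m$. At $p(x)$ only the word $x_0\dots x_{3m-1}$ can contribute. So $\varphi\circ p\geq\one_B$, and by~\eqref{eq:cutoff} the function $\varphi\circ p$ vanishes on the orbits of $\cW^{\bZ}$. By~\eqref{eq:Ck} and the choice of $N$,
\begin{equation}\label{eq:small}
m^3b^{-1}\|\varphi\|_{\cC^k}=o(1).
\end{equation}

We need a one-sided version of $\varphi$ with the same sign properties, and use the usual sub-action. The Birkhoff sums of $f=\varphi^+-\one_B$ are bounded below by $-C\|\varphi\|_{\cC^1}$. Put
\[
V(x)=\inf\{S_nf(y):n\geq0,\ \sigma^ny=x\},\qquad\varphi_1=f+V-V\circ\sigma,\qquad\Phi=\one_B+\varphi_1 .
\]
Then $\varphi_1\geq0$, $\|\varphi_1\|\leq e^{Cm}$ and $\|\Phi\|_\infty\leq C\|\varphi\|_{\cC^1}$, and $\Phi$ is cohomologous to $\varphi\circ p$. The sum of $\varphi_1$ over each periodic orbit in $H$ is zero, so $\varphi_1=0$ on $H$.

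We shall use the following form of Rouch\'e's theorem. Let $P,Q$ be holomorphic families of bounded operators on a closed disk. Suppose that $\|P^{-1}\|\leq R$ on the boundary circle, that $\|P-Q\|<1/(2R)$ on the disk, and that $P$ is not invertible at some point. Then $\|Q^{-1}\|\leq2R$ on the circle, and $Q$ is not invertible at some point. For otherwise the maximum principle would give $\|Q^{-1}\|\leq2R$ on the whole disk, and $P$ would be invertible everywhere.

\begin{lemma}\label{lem:damped}
There is $z_1\in\mathbb{C}$ with $|z_1|\leq4\epsilon$ such that $1$ is in the spectrum of the operator $h\mapsto\cL(e^{-(ib+z_1)r-m^2\Phi}h)$ on $\cB$.
\end{lemma}

\begin{proof}
Let $z_0=\bigl(\log(\lambda^{-m}\#\cW)-i\theta\bigr)/T$, and let $D$ be the disk $|z-z_0|\leq1/(10T)$. On $D$ we have $|z|\leq4\epsilon$. Throughout the proof $s=ib+z$ with $z\in D$.

\emph{Step 1: the operator on $H_0$.} On Lipschitz functions on $H_0$ use the norm $\|h\|_*=\|h\|_\infty+b^{-2}\Lip h$, which is within a factor $e^{Cm}$ of $\|h\|$. Define
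\[
\cP h(x)=\frac1{\#\cW}\sum_{w\in\cW}h(wx),\qquad\widehat\cK_sh(x)=\lambda^{-m}\sum_{w\in\cW}e^{-s\hat r(wx)}h(wx).
\]
Let $\Pi$ be integration against the uniform Bernoulli measure on blocks. Then $\|\cP^n-\Pi\|_*\leq\min(2,\,2b^2\vartheta^{nm})\leq C2^{-n}$. So
\[
(1-y\cP)^{-1}=\frac{\Pi}{1-y}+\sum_{n\geq0}y^n(\cP^n-\Pi),\qquad y=e^{-(z-z_0)T},
\]
has norm at most $C$ for $z\in\partial D$, while $1-y\cP$ is not invertible at $z_0$.

By Lemma~\ref{lem:phase}, the functions $x\mapsto e^{i\theta+zT-s\hat r(wx)}-1$ are uniformly $o(1)$ and have Lipschitz constant $O(b)$. Hence $\|\widehat\cK_s-y\cP\|_*=o(1)$ on $D$. By Rouch\'e's theorem, $1-\widehat\cK_s$ has an inverse of norm at most $C$ on $\partial D$, and is not invertible at some point of $D$.

\emph{Step 2: the operator on $H$.} For functions on $H$ let
\[
\cK_sh(x)=\lambda^{-1}\sum_{y\in H,\ \sigma y=x}e^{-sr(y)}h(y).
\]
This operator permutes the spaces of functions on the $H_i$ cyclically, and $\|\cK_s^t\|\leq e^{Cm}$ for $t\leq m$. On $H_0$, multiplication by $e^{s\kappa}$ conjugates $\cK_s^m$ to $\widehat\cK_s$. To solve $(1-\cK_s)h=f$, one solves $(1-\cK_s^m)h=\sum_{t<m}\cK_s^tf$ on $H_0$, and then finds $h$ on $H_1,\dots,H_{m-1}$ from $h=f+\cK_sh$. Thus $1-\cK_s$ is invertible exactly when $1-\widehat\cK_s$ is, and $\|(1-\cK_s)^{-1}\|\leq e^{Cm}$ on $\partial D$.

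\emph{Step 3: the operator on $\Sigma^+$.} Let $\cM_sh=\cL\bigl((1-\one_B)e^{-sr-m^2\varphi_1}h\bigr)$. Then $(\cM_sh)|_H=\cK_s(h|_H)$, so the space $\cB_0$ of functions vanishing on $H$ is invariant. Put $\rho=e^{a_0R_0}$. As $\varphi_1\geq0$ and $\one_B$ depends on $3m$ symbols, the usual estimates give
\[
\|\cM_s^nh\|\leq e^{Cm}\rho^n\bigl(\|h\|_\infty+\vartheta^n\Lip h\bigr).
\]
The points contributing to $\cM_s^nh(x)$ begin with an $H$-word of length $n$. So for $h\in\cB_0$ we also have $\|\cM_s^nh\|_\infty\leq C\rho^n\vartheta^n\Lip h$, and consequently
\[
\|\cM_s^{2n}h\|\leq e^{Cm}(\rho^2\vartheta)^n\|h\| .
\]
By~\eqref{eq:a0}, $1-\cM_s$ is invertible on $\cB_0$, with inverse of norm at most $e^{Cm}$. Lipschitz functions on $H$ extend to $\Sigma^+$ with comparable norm, so $\cK_s$ is the operator induced on $\cB/\cB_0$. It follows that $1-\cM_s$ is invertible exactly when $1-\cK_s$ is, and that $\|(1-\cM_s)^{-1}\|\leq e^{Cm}$ on $\partial D$.

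Finally,
\[
\cL(e^{-sr-m^2\Phi}h)-\cM_sh=e^{-m^2}\cL\bigl(\one_Be^{-sr-m^2\varphi_1}h\bigr),
\]
and this operator has norm at most $e^{Cm-m^2}$. A second application of Rouch\'e's theorem completes the proof.
\end{proof}

\subsection*{From damping to a real time change}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
Consider the holomorphic family of operators
\[
\cL_{z,\zeta}h=\cL\bigl(e^{-(ib+z)(r+\xi\Phi)}h\bigr),\qquad\xi=\frac{m^3\zeta}{ib},
\]
on the compact set
\[
Q=\bigl\{(z,\zeta):\ |\Re z|\leq a_0,\ |\Im z|\leq1,\ 0\leq\Re\zeta\leq1,\ |\Im\zeta|\leq1\bigr\}.
\]
The number $\xi$ is real on the face $\Re\zeta=0$. On $Q$ we have $\Re\bigl((ib+z)\xi\bigr)\geq-4m^3/b$. Since $\Phi\geq0$, it follows from~\eqref{eq:small} that the real part of the exponent is at most $-r\Re z+o(1)$.

For $f\in\cB$, the operator $h\mapsto\cL(e^fh)$ has spectral radius at most $e^{\sup\Re f}$ and essential spectral radius at most $\vartheta e^{\sup\Re f}$~\cite{PP}. By~\eqref{eq:a0}, the essential spectral radius of $\cL_{z,\zeta}$ is less than $1$ on $Q$. Let
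\[
\cZ=\{(z,\zeta)\in Q:\ 1\text{ is an eigenvalue of }\cL_{z,\zeta}\}.
\]
This set is compact, and $\Re z\leq o(1)$ on it. By analytic Fredholm theory, in the interior of $Q$ it is locally the zero set of a holomorphic function of two variables. So every interior point of $\cZ$ lies on a non-constant holomorphic disk in $\cZ$, and a strictly plurisubharmonic function has no local maximum there. Adding a small multiple of $|z|^2+|\zeta|^2$ and passing to the limit, we see that the pluriharmonic function
\[
\Theta=\Re(z+z^2)+\Re(\zeta^2-2\zeta)
\]
attains its maximum over $\cZ$ at a point of $\partial Q$.

By Lemma~\ref{lem:damped}, $\cZ$ contains the point $(z_1,\zeta_1)$ with $\zeta_1=ib/\bigl(m(ib+z_1)\bigr)$. So the maximum is at least $-4\epsilon-16\epsilon^2-o(1)\geq-5\epsilon$.

On $\cZ$ the first term of $\Theta$ is at most $o(1)$, and the second is at most $0$. We examine the faces of $Q$.
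\begin{itemize}
\item The face $\Re z=a_0$ does not meet $\cZ$.
\item On the face $\Re z=-a_0$ we have $\Theta\leq-a_0/2<-5\epsilon$.
\item On the faces $|\Im z|=1$, $\Re\zeta=1$ and $|\Im\zeta|=1$ we have $\Theta\leq-1+o(1)$ on $\cZ$.
\end{itemize}
The maximum is therefore attained at a point with $\Re\zeta=0$. There $\Re z+(\Re z)^2\geq-5\epsilon$, and hence $\Re z\geq-10\epsilon$.

For this point take $s=ib+z$, $\tau'=\tau_1+\xi\varphi$ and $r'=r+\xi\Phi$. The number $\xi$ is real and $|\xi|\leq m^3/b$. By~\eqref{eq:small}, for large $m$ we have $\|\tau'-\tau\|_{\cC^k}<\epsilon$ and $r'\geq1$.
\end{proof}

\section{Non-robust rate of mixing}\label{sec:rate}

We now complete the proof of Theorem~\ref{thm:B}, by converting the eigenvalue of Proposition~\ref{prop:res} into a bound on the rate for smooth observables.

\begin{lemma}\label{lem:rate}
There is $\alpha_0>0$, depending only on $F$, the Markov partition and $\vartheta$, with the following property. If $\tau'$ is given by Proposition~\ref{prop:res}, then $\gamma_j(X_{\tau'})\leq10\epsilon(1+2j/\alpha_0)$ for every $j\geq1$.
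\end{lemma}

\begin{proof}
Write $\tau'\circ p=r'+\kappa\circ\sigma-\kappa$. The map $(p(x),t)\mapsto(x,t+\kappa(x))$ identifies the flow of $X_{\tau'}$, with its SRB measure, with the suspension $Y^t$ of $(\Sigma,\mu)$ under $r'$. On the latter define
\[
\Psi(x,t)=\frac{h(x)}{h_0(x)}\,e^{-st},\qquad0\leq t<r'(x).
\]
Let $\phi(x,t)$ be bounded and depend on $x$ only through its future. The eigenvalue equation gives $\int he^{-sr'}f\circ\sigma\,d\nu=\int hf\,d\nu$ for bounded $f$. For $0\leq t\leq1$ we split the integral according to whether the orbit has crossed the roof. Up to the normalising constant,
\begin{align*}
\int\Psi\cdot\phi\circ Y^t&=e^{st}\int h(x)\Bigl(\int_t^{r'(x)}e^{-sy}\phi(x,y)\,dy+e^{-sr'(x)}\int_0^te^{-sy}\phi(\sigma x,y)\,dy\Bigr)d\nu(x)\\
&=e^{st}\int\Psi\cdot\phi .
\end{align*}
By iteration this holds for all $t\geq0$. Taking $\phi=1$ shows that $\Psi$ has mean zero, as $s\neq0$. Taking $\phi=\overline\Psi$ gives
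\begin{equation}\label{eq:lower}
|\rho_{\overline\Psi,\Psi}(t)|\geq\|\Psi\|_{L^2}^2\,e^{-10\epsilon t}.
\end{equation}

It remains to smooth $\Psi$, regarded as a bounded function on $\Lambda$. Outside a set of $\mu$-measure exponentially small in $n$, the word $\omega$ occurs in $x$ both within $[n,2n]$ and within $[-2n,-n]$. For such $x$, the Markov property shows that every point of $\Omega$ within distance $e^{-C_1n}$ of $p(x)$ has the same symbols as $x$ on $[-n,n]$. The exponents here depend only on $F$ and the partition, since $\omega$ can be fixed once and for all.

In the coordinates $(x,t)$, the function $\Psi$ is Lipschitz apart from jumps along finitely many Lipschitz graphs. Hence there is $\alpha_0>0$, depending only on the stated data, such that the essential oscillation of $\Psi$ on the ball of radius $\eta$ around a point is $O(\eta^{\alpha_0})$, except for a set of points of measure $O(\eta^{\alpha_0})$. Averaging with a smooth partition of unity at scale $\eta$ gives uniformly bounded functions $\Psi_\eta$ with
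\[
\|\Psi-\Psi_\eta\|_{L^1}=O(\eta^{\alpha_0}),\qquad\|\Psi_\eta\|_{\cC^j}=O(\eta^{-j}).
\]
The implied constants may depend on the flow.

Suppose that $0<\gamma<\gamma_j(X_{\tau'})$. Then~\eqref{eq:lower} yields
\[
e^{-10\epsilon t}\leq C\bigl(\eta^{\alpha_0}+\eta^{-2j}e^{-\gamma t}\bigr).
\]
Take $\eta=e^{-\gamma t/(2j+\alpha_0)}$ and let $t\to\infty$. We obtain $\gamma\alpha_0/(2j+\alpha_0)\leq10\epsilon$.
\end{proof}

For large $n$ apply Proposition~\ref{prop:res} with $k=n$ and $\epsilon=1/n$, and let $X_n=X_{\tau'}$. These time changes converge to $X$ in the $\cC^\infty$ topology, and by Lemma~\ref{lem:rate} their rates $\gamma_j(X_n)$ tend to zero for every $j$. Together with Lemma~\ref{lem:mix}, this proves Theorem~\ref{thm:B}.

\end{document}
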